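\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cN}{\mathcal N}
\newcommand{\ii}{{\mathbf i}}\newcommand{\p}{\partial}
\newcommand{\om}{\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}\newcommand{\vt}{\vartheta}
\newcommand{\Leb}{\operatorname{Leb}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[KAM with arbitrary dispersion]{KAM for multidimensional PDEs with arbitrary dispersion:\\ a normal form theorem for unbounded perturbations}
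\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an abstract KAM theorem, with reducibility, for Hamiltonian PDEs on flat tori of any dimension whose normal frequencies grow like $|a|^\beta$, $\beta>0$. The perturbation may have any order below $\max(0,\min(\beta,2-\beta))$, so it may be unbounded when $\beta<2$. Above this order the theorem is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{The phase space}
Fix $n,d\ge1$ and any Euclidean norm $|\cdot|$ on $\R^d$, that is, a flat torus. Let $\cL=\F\sqcup\cL_\infty$, with $\F$ finite and $\cL_\infty\subset\Z^d$. Put $|a|=0$ on $\F$ and $\br a=(1+|a|^2)^{1/2}$. Let $Y_q$ be the space of $w\in(\C^2)^\cL$ with
$$\|w\|_q^2=\sum\br a^{2q}|w_a|^2<\infty .$$
A function $\mathcal H(r,\theta,w)$, with $r\in\R^n$ and $\theta\in\T^n$, generates the system
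$$\dot\theta=\p_r\mathcal H,\qquad \dot r=-\p_\theta\mathcal H,\qquad \dot w=J\nabla_w\mathcal H,$$
where $J$ sends each $w_a=(x_a,y_a)$ to $(-y_a,x_a)$. In the coordinates $z_a,\bar z_a=(x_a\pm\ii y_a)/\sqrt2$ the last equation reads $\dot z=\ii\p_{\bar z}\mathcal H$.

\subsubsection{A perturbation problem}
Consider
\begin{equation}\label{h}
h=\br{\om,r}+\tfrac12\br{w,Aw}=\br{\om,r}+\tfrac12\br{w_\F,Hw_\F}+\sum_{a\in\cL_\infty}\lambda_az_a\bar z_a .
\end{equation}
The vector $\om$, the numbers $\lambda_a$ and the symmetric matrix $H$ are real $C^2$ functions of a parameter $\rho$ in a closed finite-dimensional ball $\D$. We ask whether the torus $\{r=0,w=0\}$ survives in $h+f$, and whether the normal variational equation along it can be reduced to constant coefficients.

Eliasson, Gr\'ebert and Kuksin \cite{EGK2,EGK} proved this for $\lambda_a\approx|a|^2$, the square torus and regularizing $f$. Their measure estimate uses that $|a|^2-|b|^2$ is an integer. The Schr\"odinger equation had been treated in \cite{EK}. Multiscale methods give quasi-periodic solutions of semilinear wave and Schr\"odinger equations, also on flat tori, but they do not give reducibility \cite{Bo,BB,BM}. For the wave equation see the discussion in \cite{Y}, and \cite{M} for a class of reducible linear equations.

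For unbounded perturbations and $d\ge2$, the results known to us concern special equations or special solutions. They include linear transport equations \cite{BLM1}, time-periodic solutions \cite{XYY}, solutions with at most $d$ frequencies \cite{YY}, and the linearly stable traveling water waves of \cite{FMT}, which rely on conservation of momentum and on a generic lattice.

\subsubsection{Symbols}
Fix $m\in\R$ and $0\le\delta\le1$, and put $m_+=\max(m,0)$. Let $[a-b]=|a-b|$ if $\delta>0$, and $[a-b]=\min_\pm|a\pm b|$ if $\delta=0$. For a scalar matrix $K$ on $\Z^d\times\Z^d$ set $(\Delta_iK)_a^b=K_{a+e_i}^{b+e_i}-K_a^b$ and
$$|K|_{m,s}=\sup_{|\alpha|\le s}\ \sup_{a,b}\ \br a^{\delta|\alpha|-m}(1+[a-b])^s|(\Delta^\alpha K)_a^b| .$$
Matrices on $\cL_\infty$ are extended by zero. A symmetric operator $B$ on the phase space determines three scalar matrices by
$$\tfrac12\br{w,Bw}=\sum \big(P_a^b\bar z_az_b+\tfrac12Q_a^b\bar z_a\bar z_b+\tfrac12\tilde Q_a^bz_az_b\big)\qquad(w_\F=0).$$
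We put
$$|B|_{m,s}=|P|_{m,s}+|(Q_a^{-b})|_{m,s}+|(\tilde Q_a^{-b})|_{m,s}+\sup_{a\in\F,\,b\in\cL}\br b^s|B_a^b| .$$
For $\delta=1$ these norms describe pseudo-differential operators of order $m$. For $\delta=0$ and $m=-\varkappa$ they describe the decay used in \cite{EGK2}, with a power in place of the exponential.

\subsubsection{Conditions on the unperturbed Hamiltonian}
Let $\beta>0$.
\begin{itemize}
\item[A1] {\it -- spectral asymptotics.} We have $\lambda_a=|a|^\beta+c(\rho)+\tilde\lambda_a(\rho)$, where $c$ is bounded and $\tilde\lambda$ extends to $\Z^d$ with $\sup_\rho|\diag\tilde\lambda|_{m,s}<\infty$ for all $s$. Moreover $|\p_\rho^j\lambda_a|\le C\br a^{m_+}$ for $|j|=1,2$.
\item[A2] {\it -- non-degeneracy.} The map $\om$ is a submersion, and $JH(\rho)$ has simple eigenvalues $\ii\nu_j(\rho)$. For all $k\in\Z^n$ each of the functions
\begin{equation}\label{A2}
\br{k,\om}+\lambda_a+\lambda_b,\qquad\br{k,\om}+\lambda_a+\nu_j,\qquad\br{k,\om}+\nu_i-\nu_j\quad(i\ne j)
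\end{equation}
vanishes only on a set of measure zero.
\end{itemize}
No separation or transversality is required of the differences $\lambda_a-\lambda_b$.

\subsubsection{Conditions on the perturbation}
Let $\cO(\sigma,\mu)$ be the complex domain $|r|<\mu$, $|\Im\theta|<\sigma$, $\|w\|_p<\mu$, and let $p'=p-m_+$. We consider real holomorphic functions $f$ on $\cO(\sigma,\mu)$, of class $C^2$ in $\rho$, which satisfy:
\begin{itemize}
\item[R1] {\it -- first differential.} $\nabla_wf$ is holomorphic with values in $Y_{p'}$.
\item[R2] {\it -- second differential.} $|\nabla_w^2f|_{m,s}$ is bounded.
\end{itemize}
The size of $f$ is
$$|f|_{\sigma,\mu}=\max_{|j|\le2}\ \sup_{\cO(\sigma,\mu)\times\D}\big(|\p_\rho^jf|+\|\p_\rho^j\nabla_wf\|_{p'}+|\p_\rho^j\nabla^2_wf|_{m,s}\big).$$

\subsubsection{The normal form theorem}
Define
$$m_c(\beta)=\max\big(0,\min(\beta,2-\beta)\big).$$

\begin{theorem}\label{main}
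Let $\beta>0$ and $m<\min(\delta,m_c(\beta))$. There is a positive $\ka<\min(\beta,1)$, and for every $q\ge\beta$ there are $s$ and $p_0$, with the following property. Let $h$ satisfy A1--A2, and let $p\ge p_0$ and $\sigma,\mu>0$. If $f$ satisfies R1--R2 and $\eps=|f|_{\sigma,\mu}$ is small enough, then there is a set $\D'\subset\D$, with $\Leb(\D\setminus\D')\to0$ as $\eps\to0$, such that the following holds for $\rho\in\D'$.
\begin{itemize}
\item[(i)] There is a $C^\infty$ symplectic map $\Psi$ on the real part of $\cO(\sigma,\mu/2)$, which is $\sqrt\eps$-close to the identity, affine in $(r,w)$, and acts on $(\theta,w)$ by $(\phi(\theta),w+u(\theta))$, such that
$$(h+f)\circ\Psi=\mathrm{const}+\br{\om',r}+\tfrac12\br{w,(A+B(\theta))w}+O\big(|r|^2+|r|\|w\|_p+\|w\|_p^3\big).$$
Here $|\om'-\om|$ and $|B|_{m,s}$ are at most $\sqrt\eps$.
\item[(ii)] There are real linear symplectic maps $\Phi(\theta)$, $\theta\in\T^n$, such that $w=\Phi(\theta+t\om')w'$ transforms $\dot w=J(A+B(\theta+t\om'))w$ into $\dot w'=JA'w'$. The operator $A'$ has the form \eqref{h}, with real frequencies $\lambda'_a=\lambda_a+O(\br a^\ka)$ and with $H'\to H$ as $\eps\to0$. The operators
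$$\p_\theta^\alpha\Phi^{\pm1}:Y_{q'+\ka|\alpha|}\to Y_{q'}$$
are bounded uniformly in $\theta$ when both indices lie in $[-q,q]$.
\end{itemize}
\end{theorem}

Thus $\Psi(\{0\}\times\T^n\times\{0\})$ is a reducible invariant torus, and it is linearly stable if $\F=\emptyset$. In the usual applications $\delta=1$, and the only restriction on the order is $m<m_c(\beta)$. This threshold cannot be raised.

\begin{theorem}\label{sharp}
Let $d\ge3$, $n\ge2$, $\beta>0$, $\delta=1$ and $m>m_c(\beta)$. There are $\sigma>0$ and $h$ satisfying A1--A2 with the following property. For all $s,p$ there are arbitrarily small $f$ satisfying R1--R2 for which the conclusion of Theorem \ref{main} fails at every $\rho\in\D$, even with $\ka=\beta$.
\end{theorem}

Theorem \ref{main} goes beyond the theorem of \cite{EGK2} in three ways.
\begin{itemize}
\item The exponent $2$ is replaced by any $\beta>0$, and the square torus by any flat torus. Any positive amount of regularization suffices.
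\item For $\beta<2$ the perturbation may be unbounded, and it need not conserve momentum. This covers, in every dimension, the fractional Schr\"odinger and half-wave equations, and Klein--Gordon equations with Hamiltonian perturbations of any order less than one (Section \ref{sEx}).
\item The assumptions on $\lambda_a-\lambda_b$ and on $\br{k,\om}+\lambda_a-\lambda_b$ are removed, and finite smoothness in space is enough.
\end{itemize}

In other respects we obtain less. We assume that $JH$ has simple spectrum and that the data are $C^2$ in $\rho$, and we do not track the constants needed for singular perturbations. The map $\Psi$ is smooth rather than analytic. The map $\Phi$ need not be close to the identity, and it is controlled only in a prescribed range of norms. A holomorphic $\Phi$ does not exist in general: for $f=\eps\cos\theta_1\sum\br a^m|z_a|^2$ with $m>0$ the linear flow is not norm continuous in $\theta$. We do not decide the endpoint $m=m_c(\beta)$.

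The proof uses several known ideas. Regularization followed by a KAM reduction with loss of derivatives comes from \cite{BBM,BBHM}. The resonant normal form is modelled on \cite{BLM2}, with the time frequencies included among the resonances. The confinement of chains adapts the arguments of Nekhoroshev \cite{N} and Bourgain \cite{Bo}; for $\beta=1$ it needs a quadratic Diophantine condition, as in \cite{Bo,BB}. Resonances are removed by rotations as in \cite{E}. The Newton scheme leaves the quadratic part variable, as in \cite{Bo1}.

Our reducing transformations are not continuous in $\rho$, so the usual measure estimates are not available. We replace them by an estimate for the original operator (Lemmas \ref{lMel} and \ref{lPack}).

\subsubsection{Notation}
The bilinear pairing is $\br{\cdot,\cdot}$ and the Hermitian one is $(\cdot,\cdot)$. We write $\p_\om=\br{\om,\p_\theta}$. The projection on the Fourier modes $|k|\le N$ in $\theta$ is $\Pi_N$, and the projection on the sites $|a|\le T$ is $\pi_T$. Constants $c,C>0$ may change from line to line. They are independent of $\rho$, $\eps$ and the large parameters $R,N$.

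\section{Preliminaries}

\subsection{The linear problem}
Decreasing $\delta$ weakens the assumptions. So we take $\delta=0$ if $m<0$, and $m<\delta<\min(1,2-\beta)$ otherwise. Fix $\eta>0$ such that
\begin{equation}\label{eta}
\begin{gathered}
m+2\eta\le\delta,\qquad m_++2\eta\le\min(\beta,1),\\
\delta+\eta\le\min(1,2-\beta)\ \text{ if }\beta<2,\qquad\eta\le1-\beta\ \text{ if }\beta<1 .
\end{gathered}
\end{equation}
Put $\ka_i=\min(\beta,1)-\eta/(2+i)$ for $i=0,1,2$, and $\ka_3=\beta$. Fix $\vt>0$ with $\ka_i\le(1-4\vt)\ka_{i+1}$. Theorem \ref{main} will hold with $\ka=\ka_1$.

From now on $\om_{\rm up}$ denotes the frequency map of \eqref{h}. Let $R$ be large. Up to and including Lemma \ref{lGood} we consider any $\om(\rho)$ and any real symmetric $B(\theta,\rho)$ with
\begin{equation}\label{hyp}
|\om-\om_{\rm up}|_{C^2}\le R^{-s},\qquad|\p_\rho^j\p_\theta^\alpha B|_{m,s}\le R^{-s}\quad(|j|\le2,\ |\alpha|\le s).
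\end{equation}
We set $X=J(A+B)$ and $L=\p_\om-X$. A change of variables $\Phi(\theta)$ gives $\Phi^{-1}L\Phi=\p_\om-X^\Phi$, where $X^\Phi=\Phi^{-1}(X\Phi-\p_\om\Phi)$.

\subsection{A matrix algebra}
A matrix $K(\theta)$ constructed from $B$ is a {\it small symbol of order $m'$} if, for any prescribed $s'$, we have $|\p^\alpha_\theta K|_{m',s'}\le R^{-s'}$ for $|\alpha|\le s'$ once $s$ is large enough. Only finitely many such matrices will occur.

\begin{lemma}\label{lSym}
\begin{itemize}
\item[(i)] Orders add under products, and a commutator of scalar matrices gains $\delta$. Transposition, conjugation and $K_a^b\mapsto K_{-a}^{-b}$ preserve the order.
\item[(ii)] Multiplying $\hat K_a^b(l)$ by $\phi_a^b(l)$ adds $m''$ to the order, provided
\begin{equation}\label{mult}
|\Delta^\alpha\phi_a^b(l)|\le C_\alpha(1+|l|+[a-b])^{C_\alpha}\br a^{m''-\delta|\alpha|}.
\end{equation}
\item[(iii)] Let $g$ be real and satisfy \eqref{mult} with $m''=0$ for $\alpha\ne0$. If $F$ and all its derivatives are bounded, then $F(g)$ satisfies \eqref{mult} with $m''=0$.
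\end{itemize}
\end{lemma}

\begin{proof}
For $\delta=0$ it suffices to use the triangle inequality for $[\cdot]$ and $\br a\le C\br b(1+[a-b])$. For $\delta>0$ write $K_v(a)=K_{a+v}^a$. Then
$$(KK')_v(a)=\sum_{v'+v''=v}K_{v'}(a+v'')K'_{v''}(a).$$
Replacing $a+v''$ by $a$ gives an expression symmetric in $K,K'$. The error is a sum of $O(|v''|)$ first differences. This and Leibniz' rule give (i) and (ii). Part (iii) follows by induction from $\Delta_iF(g)=\Delta_ig\int_0^1F'(g+t\Delta_ig)\,dt$.
\end{proof}

\subsection{Flows}
Put $t_a=\max(|a|,R)$ and $\|w\|_{(q)}^2=\sum t_a^{2q}|w_a|^2$. A real symplectic $\Phi(\theta)$ is {\it $(\ka,q)$-regular} if
$$\|\p_\theta^\alpha\Phi^{\pm1}w\|_{(q')}\le C\|w\|_{(q'+\ka|\alpha|)}$$
when both indices lie in $[-q,q]$. Products of such maps are regular, and their adjoints obey the same bounds.

If $T\ge R$ and $q'\ge0$, then $\|\p^\alpha_\theta\Phi\pi_Tw\|_{(q')}\le CT^{q'+\ka|\alpha|}\|w\|_0$. For fixed $\vt'>0$ this gives the tail estimates
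\begin{equation}\label{tail}
\begin{aligned}
\sum_{|l|>K}\hat\Phi(l)e^{\ii\br{l,\theta}}\pi_T&=O(K^{C-cq})&&\text{if }T^\ka\le K^{1-\vt'},\\
(1-\pi_K)\Phi\pi_T&=O(K^{C-cq})&&\text{if }T\le K^{1-\vt'}.
\end{aligned}
\end{equation}
They hold in $C^1(\T^n,\mathcal B(Y_0,Y_\beta))$, also for $\Phi^{-1}$ and the adjoints. The numbers $c,C$ in the exponents do not depend on $q$.

A matrix $\cR(\theta)$ is {\it $S$-small} if $|\hat\cR_a^b(k)|\le C(|k|+t_a+t_b)^{-S}$. Up to a change of exponents, this means that many derivatives of $\cR$ are bounded from $\|\cdot\|_{(-q)}$ to $\|\cdot\|_{(q)}$, with $q$ large. Hence for each $S$ there is $S_1$ such that small symbols of order $-S_1$ are $S$-small, and so are conjugates of $S_1$-small matrices by $(\ka_i,S_1)$-regular maps. We call a term {\it negligible} if it can be made $S$-small for any prescribed $S$.

Let $G(\theta)$ be a real Hamiltonian small symbol which either has negative order, or equals $\ii\Gamma$ in the coordinates $z$, with $\Gamma$ Hermitian of order at most $\ka_0$. Then $e^{tG}$, $|t|\le1$, is $(\ka_0,q)$-regular for any prescribed $q$. Indeed, in the first case $G$ is bounded in each norm, by Schur's test. In the second case $[\Gamma,\diag t_a^{q'}]\diag t_a^{-q'}$ is bounded on $Y_0$, because $\ka_0<1$, and the energy estimate bounds the flow. By Duhamel's formula each $\theta$-derivative costs at most $\ka_0$ derivatives.

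With $X_1=[X,G]-\p_\om G$ and $X_{j+1}=[X_j,G]$, Taylor's formula gives
\begin{equation}\label{Lie}
X^{e^G}=X+\sum_{j=1}^{M}\frac{X_j}{j!}+\frac1{M!}\int_0^1(1-t)^Me^{-tG}X_{M+1}e^{tG}\,dt .
\end{equation}
If the orders of the $X_j$ tend to $-\infty$, the integral is negligible for large $M$.

\subsection{Rotations}\label{sRot}
A {\it system of links} is a set of triples $(a,b,l)\in\cL_\infty^2\times\Z^n$ which is invariant under $(a,b,l)\mapsto(b,a,-l)$. A {\it chain} from $a_0$ to $a_j$ is a sequence of links $(a_i,a_{i-1},l_i)$, and its {\it label} is $\sum l_i$. It is {\it simple} if no site repeats, except possibly $a_j=a_0$. Every chain decomposes into a simple chain and simple closed chains.

Suppose that closed chains have label $0$, and that chains starting at $a$ have labels of norm at most $t_a^\ka$. Choose a base point in each connected component, and let $k_a$ be the label of a chain from it to $a$. Then $|k_a|\le t_a^\ka$, and $l=k_a-k_b$ on every link. The {\it rotation} $z_a\mapsto e^{\ii\br{k_a,\theta}}z_a$ is $(\ka,q)$-regular for all $q$. It replaces $\lambda_a$ by $\lambda_a-\br{k_a,\om}$, and it moves the Fourier mode $l$ of an entry $P_a^b$ to $l-k_a+k_b$.

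\section{Normal form matrices and the reducibility theorem}

The next result is proved in this section and the following one.

\begin{theorem}\label{red}
For every $q$ there is $s$ such that, under \eqref{hyp} and for large $R$, the following holds on a set $\D'$ with $\Leb(\D\setminus\D')\to0$ as $R\to\infty$. There is a $(\ka_1,q)$-regular $\Phi$ with $X^\Phi=JA'$, where $A'$ has the form \eqref{h}, $|\lambda'_a-\lambda_a|\le Ct_a^{\ka_1}$ and $\|H'-H\|\le R^{-1}$. Moreover \eqref{D1} below holds, and
\begin{equation}\label{first}
\|(\ii\br{k,\om}-JA')^{-1}\pi_T\|\le C(|k|+T)^{\tau_1}\qquad(k\in\Z^n,\ T\ge R),
\end{equation}
with $\tau_1$ independent of $q$.
\end{theorem}

\subsection{Chains of resonances}
Let $\eta_1>0$ be small compared with $\eta$. We require
\begin{equation}\label{D1}
|\br{k,\om}|\ge R^{-\eta_1}|k|^{-n}\qquad(k\ne0).
\end{equation}
Given $\ell_i=(l_i,v_i)\in\Z^n\times\Z^d$ with linearly independent $v_i$, define $\xi\in\operatorname{span}(v_i)$ by $\br{\xi,v_i}=\br{l_i,\om}$, using the scalar product of $|\cdot|$. For all such families we require
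\begin{equation}\label{D2}
\big||\xi|-1\big|\ge R^{-\eta_1}(\max|\ell_i|)^{-d(n+d)-1}.
\end{equation}
Since $|\xi|$ is homogeneous of degree one in $\om$, the set $\big||\xi|-1\big|<\epsilon$ has measure $O(\epsilon)$ in a bounded region. Since $\om(\rho)$ is a submersion, \eqref{D1} and \eqref{D2} exclude parameters of measure $O(R^{-\eta_1})$.

Call $(a,b,l)$ a {\it resonant link} if $|a|,|b|>R$ and, with $t=\max(|a|,|b|)$,
$$|l|+[a-b]\le t^{\eta_1},\qquad|\br{l,\om}-\lambda_a+\lambda_b|\le t^{-\eta}.$$

\begin{lemma}\label{lChain}
If $\eta_1$ is small, closed chains of resonant links have label $0$, and a chain starting at $a_0$ has a label of norm at most $|a_0|^{\ka_0}$.
\end{lemma}

\begin{proof}
By A1 and \eqref{eta}, a resonant link satisfies
\begin{equation}\label{link}
\big|\br{l,\om}-|a|^\beta+|b|^\beta\big|\le Ct^{\eta_1-\eta}.
\end{equation}
If $\beta<1$, this gives $|\br{l,\om}|\le Ct^{\eta_1-\eta}$, so $l=0$ by \eqref{D1}.

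Let $\beta\ge1$. Put $T=|a_0|$, $K=(2T)^{\eta_1}$ and $D_0=\max(1,T^{2-\beta-\eta})\le T^{1-\eta}$. The exponents of $K$ below depend only on $n$ and $d$. Changing the signs of some $a_i$, $i\ge1$, we may assume that $v_i=a_i-a_{i-1}$ has length $[a_i-a_{i-1}]$. This preserves \eqref{link}. Call $\ell_i=(l_i,v_i)$ the steps, and set
$$g(a)=\nabla|a|^\beta,\qquad F_a(l,v)=\br{l,\om}-\br{g(a),v}.$$
Inside the ball $|a-a_0|\le T/2$ we have $|\ell_i|\le K$ and $|F_{a_i}(\ell_i)|\le K^CT^{\beta-2}D_0$.

{\it The diameter.} We claim that a subchain in this ball whose steps span a space $V$ of dimension $j$ has diameter at most $D_j=K^{C_j}D_0$, where the $C_j$ increase. This is clear for $j=0$. Assume it for smaller dimensions, and take two sites $a,a'$ of the subchain with $|a-a'|>D_{j-1}$.

Follow the subchain from $a$ towards $a'$ until its distance from $a$ first exceeds $D_{j-1}$. By induction the steps met on the way span $V$. Since $|\nabla g|\le CT^{\beta-2}$, Cramer's rule for these integer vectors gives
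\begin{equation}\label{Fa}
|F_a(y)|\le K^CT^{\beta-2}D_{j-1}|y|\qquad(y\in V).
\end{equation}
The same holds at $a'$. Choose steps whose components $v_i$ form a basis of the projection $V'$ of $V$ to $\R^d$. Using them, lift $a-a'$ to $y\in V$ with $|y|\le K^C|a-a'|$. Then
\begin{equation}\label{conv}
\br{g(a)-g(a'),a-a'}=F_{a'}(y)-F_a(y)\le K^CT^{\beta-2}D_{j-1}|a-a'| .
\end{equation}
If $\beta>1$, the left side is at least $cT^{\beta-2}|a-a'|^2$, which proves the claim.

If $\beta=1$, the left side equals $\frac12(|a|+|a'|)|g(a)-g(a')|^2$. Write
$$a-a'=(|a|-|a'|)g(a)+|a'|(g(a)-g(a')).$$
By \eqref{conv}, the squared sine of the angle between $a-a'\in V'$ and the unit vector $g(a)$ is at most $K^CD_{j-1}/|a-a'|$. So the length of the projection of $g(a)$ on $V'$ differs from $1$ by at most this amount. By \eqref{Fa}, this projection is within $K^CD_{j-1}/T$ of the vector $\xi$ associated with the chosen steps. Now \eqref{D2} gives $K^{-C}\le K^CD_{j-1}/|a-a'|$, which proves the claim.

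For small $\eta_1$ we have $D_{n+d}+K<T/4$. Hence the whole chain stays in the ball and has diameter at most $K^CD_0$. In particular, a closed chain is still closed after the change of signs.

{\it The label.} Let $\beta<2$, and let $V$ be the span of all the steps. Now $T^{\beta-2}D_0=T^{-\eta}$, so $|F_{a_0}(y)|\le K^CT^{-\eta}|y|$ on $V$. If $V$ contained a nonzero vector $(l,0)$, it would contain an integer one with $|l|\le K^C$, contrary to \eqref{D1}. So $V$ is a graph over $V'$, with slope at most $K^C$. The label of a chain from $a_0$ to $a$ therefore has norm at most $K^C|a-a_0|\le T^{1-\eta/2}$. This proves both assertions.

Let $\beta\ge2$. Then $D_0=1$, so a simple chain has at most $K^C$ links, and its label $l$ satisfies $|l|\le K^C$. If it is closed, adding \eqref{link} gives $|\br{l,\om}|\le K^CT^{-\eta}$, and so $l=0$.
\end{proof}

\subsection{Regularization}

\begin{proposition}\label{pReg}
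Assume \eqref{D1} and \eqref{D2}. Given $q$ and $S$, if $s$ is large there is a $(\ka_0,q)$-regular $\Phi_1$ such that $X^{\Phi_1}=JA^1+\cR^1$ and $\cR^1$ is $S$-small. The operator $A^1$ is obtained from $A$ by replacing $\lambda_a$ with real numbers $\lambda^1_a=\lambda_a+O(t_a^{\ka_0})$, and $\lambda_a^1=\lambda_a$ for $|a|\le R$.
\end{proposition}

\begin{proof}
We set negligible terms aside as they appear. They are later conjugated by a product of regular maps, so they stay negligible.

Let $\cL_1=\{a\in\cL_\infty:|a|>R\}$. The entries of $B$ with an index outside $\cL_1$ are negligible, and the rest of $B$ is a small symbol of order $m$. All our transformations act only on $\cL_1$. There, with $\Lambda=\diag\lambda_a$,
$$Xz=\ii\big((\Lambda+P)z+Q\bar z\big),\qquad P=P^*,\quad Q={}^tQ .$$
By the order of an antilinear term $Q\bar z$ we mean that of $(Q_a^{-b})$.

{\it The antilinear part.} Suppose $Q$ has order $m'\le m$. Take $Gz=\Gamma\bar z$ with $\Gamma_a^b=-Q_a^b/(\lambda_a+\lambda_b)$. By A1 and Lemma \ref{lSym}, $G$ has order $m'-\beta<0$. Moreover $[\ii\Lambda,G]z=-\ii Q\bar z$. All other new terms in \eqref{Lie} have order at most $m'-(\beta-m_+)$. After finitely many steps $Q$ is negligible, and $P$ still has order $m$.

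{\it The non-resonant part.} Put
$$\mathsf d=\br{l,\om}-\lambda_a+\lambda_b,\qquad g=(\br a+\br b)^\eta\,\mathsf d .$$
If $\delta>0$, then $g$ satisfies the hypothesis of Lemma \ref{lSym}(iii). Indeed, up to powers of $1+|l|+[a-b]$, the contributions of $\br{l,\om}$, $|a|^\beta-|b|^\beta$ and $\tilde\lambda_a-\tilde\lambda_b$ to $\Delta^\alpha g$ are bounded by
$$\br a^{\eta-|\alpha|},\qquad\br a^{\eta+\beta-1-|\alpha|},\qquad\br a^{\eta+m-\delta-\delta|\alpha|}.$$
By \eqref{eta} these are at most $\br a^{-\delta|\alpha|}$ for $\alpha\neq0$. This is where $m<2-\beta$ is used. If $\delta=0$, any bounded multiplier is allowed.

Let $\chi$ be an even cutoff, supported in $[-1,1]$ and equal to $1$ near $0$. Suppose $X=\ii(\Lambda+Z+P)$, where $Z$ has order $m$ and is supported in $\{|g|\le1\}$, and $P$ has order $m'\le m$. Initially $Z=0$. Take $G=\ii\Gamma$ with
$$\hat\Gamma_a^b(l)=\frac{1-\chi(g)}{\ii\mathsf d}\,\hat P_a^b(l).$$
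Then $\Gamma$ is Hermitian of order $m'+\eta\le\ka_0$, and $\ii P+[\ii\Lambda,G]-\p_\om G=\ii\chi(g)P$. We add $\chi(g)P$ to $Z$. The commutator $[Z+P,\Gamma]$ has order $m+m'+\eta-\delta\le m'-\eta$, and each further commutator with $\Gamma$ lowers the order by at least $\eta$. So the new $P$ has order $m'-\eta$. After finitely many steps $P$ is negligible.

{\it The resonant part.} The coefficients $\hat Z_a^b(l)$ with $|l|+[a-b]>\max(|a|,|b|)^{\eta_1}$ are negligible. The other nonzero ones lie on resonant links. By Lemma \ref{lChain} and Section \ref{sRot}, a $(\ka_0,q)$-regular rotation turns $\Lambda+Z$ into $\Lambda+Z'$, where $Z'$ is constant and Hermitian. By Schur's test, $\|Z'z\|_{(q')}\le C\|z\|_{(q'+\ka_0)}$ in any prescribed range of $q'$.

Since $\ka_0<\beta$ and $R$ is large, $\Lambda+Z'$ is self-adjoint with compact resolvent, and $\|(\Lambda+Z')^jz\|_0\asymp\|z\|_{(j\beta)}$ in any prescribed range of $j\ge0$. Also $\pm Z'\le C\Lambda^{\ka_0/\beta}$. By the min-max principle the eigenvalues can be labelled $\lambda_a^1=\lambda_a+O(t_a^{\ka_0})$. The unitary map $U$ which diagonalizes $\Lambda+Z'$ then satisfies $\|Uz\|_{(j\beta)}\asymp\|z\|_{(j\beta)}$. By interpolation and duality it is regular.
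\end{proof}

\section{Small divisors}

Cutting $\D$ into finitely many small convex pieces, we may assume that for each $k\ne0$ there is a unit vector $\mathfrak z$ with $|\p_{\mathfrak z}\br{k,\om}|\ge c|k|$ on $\D$.

\subsection{Large Fourier modes}
Let $i\in\{0,1\}$, let $\Phi$ be $(\ka_i,q)$-regular, and let $X^\Phi=\cN+\cR$ with $\cN$ constant. We say that $\nu\in\C$ is {\it $k$-admissible} if there are vectors $e,\tilde e$ of norm at most $C$, supported in $\{t_a\le C|k|^{1/\ka_{i+1}}\}$, such that
$$(e,\tilde e)=1,\quad\cN e=\ii\nu e,\quad\cN^*\tilde e=\overline{\ii\nu}\,\tilde e,\quad\sup_\theta\big(\|\cR e\|_0+\|\cR^*\tilde e\|_0\big)\le|k|^{-\tau}.$$

\begin{lemma}\label{lMel}
There are $\tau$ and sets $\Sigma_k\subset\D$, $|k|\ge R^{\ka_1}$, with $\Leb\Sigma_k\le|k|^{-n-1}$, which depend only on $L$ and have the following property. If $q$ is large and $\rho\notin\Sigma_k$, then
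$$|\br{k,\om}+\nu-\nu'|\ge|k|^{-\tau}$$
for any $\Phi$ as above and any $k$-admissible $\nu,\nu'$.
\end{lemma}

\begin{proof}
Let $K=|k|^{1-\vt}$ and $\Pi=\Pi_K\pi_{K^{1/\ka_0}}$. Let $L_k=\Pi L\Pi$, acting on the range of $\Pi$ in $L^2(\T^n,Y_0)$, and put
$$M(\rho)=\ii\br{k,\om}-L_k\otimes I+I\otimes L_k .$$
This matrix has size at most $|k|^C$. Since $m_+\le\ka_0$, the first two $\rho$-derivatives of $L_k$ are $O(K)$. Let $\Sigma_k$ be the closed set of $\rho$ for which there are unit vectors $x,y$ with
$$\|Mx\|,\ \|M^*y\|\le|k|^{1-\tau},\qquad|(\p_{\mathfrak z}Mx,y)|\ge1 .$$
Lemma \ref{lPack} and Fubini's theorem give the measure estimate if $\tau$ is large.

Let $\nu$ be admissible, and put $\psi=\Pi\Phi e$ and $\tilde\psi=\Pi(\Phi^{-1})^*\tilde e$. We have $L\Phi e=-\ii\nu\Phi e-\Phi\cR e$, and there is a similar identity for the adjoint. By \eqref{tail}, for large $q$,
$$L_k\psi=-\ii\nu\psi+O(|k|^{-\tau}),\quad L_k^*\tilde\psi=-\overline{\ii\nu}\,\tilde\psi+O(|k|^{-\tau}),\quad(\psi,\tilde\psi)=1+o(1).$$
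The norms of $\psi$ and $\tilde\psi$ are bounded above and below. Define $\psi',\tilde\psi'$ in the same way from $\nu'$, and let $x,y$ be the normalizations of $\psi\otimes\psi'$ and $\tilde\psi\otimes\tilde\psi'$. Then
$$|(\p_{\mathfrak z}Mx,y)|\ge c|k|-CK\ge1 .$$
If $|\br{k,\om}+\nu-\nu'|<|k|^{-\tau}$, then $Mx$ and $M^*y$ are $O(|k|^{-\tau})$, and so $\rho\in\Sigma_k$.
\end{proof}

\subsection{Block decomposition}
Put $\tau_1=\tau+(\beta+1)n+2d+2$. Our last requirement is:
\begin{equation}\label{low}
\text{the functions \eqref{A2} have modulus}\ \ge R^{-\tau_1}\ \text{for }|k|\le R^\beta,\ |a|,|b|\le R .
\end{equation}
If one of them has modulus at most $1$ somewhere, its sites satisfy $\br a^\beta\le C\br k$. The normal frequencies in it then have derivatives $O(\br k^{m_+/\beta})$. So for $|k|\ge C$ its real part has $\mathfrak z$-derivative of size at least $c|k|$. These $k$ exclude a total measure $O(R^{\beta n+2d-\tau_1})$. A fixed finite number of functions remain, and by A2 and \eqref{hyp} they exclude a measure which tends to $0$.

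Let $\D'$ be the set of $\rho\notin\bigcup\Sigma_k$ which satisfy \eqref{D1}, \eqref{D2} and \eqref{low}. Fix $\rho\in\D'$.

A partition of $\cL_\infty$ into finite classes splits the complex phase space into {\it blocks} $E$: the space $(\C^2)^\F$ and, for each class, the spaces of its $z$-coordinates and of its $\bar z$-coordinates. Let $t_E$ be the maximum of $t_a$ on $E$.

\begin{lemma}\label{lBlock}
Given $q$ and $S$, if $s$ is large there is a $(\ka_1,q)$-regular $\Phi_2$ with $X^{\Phi_2}=\cN_0+\cR_0$, where $\cR_0$ is $S$-small and $\cN_0$ is $JA$ with the $\lambda_a$ changed by real amounts $O(t_a^{\ka_1})$. There is also a partition, on whose classes $t_a$ varies at most by a factor $2$, with the following property.

Let $\ii\nu,\ii\nu'$ be eigenvalues of $\cN_0$ on blocks $E,E'$, and let $t=\max(t_E,t_{E'})$. Let $|k|\le t^{\ka_2}$, with $k\ne0$ if $E=E'$. Then either $|\br{k,\om}+\nu-\nu'|\ge2$, or
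$$|\br{k,\om}+\nu-\nu'|\ge t^{-\tau_1}\quad\text{and}\quad t\le4\min(t_E,t_{E'}).$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{pReg} with $q,S$ large. Write $t_{ab}=\max(t_a,t_b)$ and $\mathsf d_{ab}(l)=\br{l,\om}-\lambda^1_a+\lambda^1_b$. Since $\lambda_a^1=|a|^\beta+O(t_a^{\ka_0})$ and $\ka_2<\beta$,
\begin{equation}\label{comp}
|\mathsf d_{ab}(l)|\le2,\quad|l|\le Ct_{ab}^{\ka_2}\quad\Longrightarrow\quad t_{ab}\le2\min(t_a,t_b).
\end{equation}
If moreover $|l|\ge\min(t_a,t_b)^{\ka_1}$, then $\lambda^1_a,\lambda^1_b$ are $l$-admissible for $\Phi_1$, and Lemma \ref{lMel} gives
\begin{equation}\label{gap}
|\mathsf d_{ab}(l)|\ge|l|^{-\tau}\ge t_{ab}^{-\tau}.
\end{equation}

Now call $(a,b,l)$ a link if $|l|\le t_{ab}^{\ka_1}$ and $|\mathsf d_{ab}(l)|\le t_{ab}^{-\tau_1}$. Consider a simple chain starting at $a_0$, and put $T=t_{a_0}$. We show by induction that its sites satisfy $T/2\le t_a\le2T$ and that its partial labels have norm at most $T^{\ka_1}$.

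Add one link, leading to $a$. By \eqref{comp}, $t_a\le4T$, so the new label $l$ satisfies $|l|\le CT^{\ka_1}$. The chain has at most $CT^d$ links, so $|\mathsf d_{aa_0}(l)|\le CT^{d-\tau_1}$. Then \eqref{comp} gives the bound on $t_a$, and \eqref{gap} excludes $|l|>T^{\ka_1}$. This completes the induction. If $a=a_0$, then \eqref{D1} forces $l=0$.

Let the classes be the connected components, and let $\Phi_2$ be $\Phi_1$ composed with the rotation of Section \ref{sRot}. The remainder stays $S$-small because $|k_a|\le t_a$.

For two $z$-blocks, or two $\bar z$-blocks, a divisor equals $\pm\mathsf d_{ab}(l)$ with $l=\pm k+k_a-k_b$. Suppose its modulus is less than $2$, so that \eqref{comp} applies. If $|l|>t_{ab}^{\ka_1}$, we use \eqref{gap}. Otherwise either $|\mathsf d_{ab}(l)|>t^{-\tau_1}$, or $(a,b,l)$ is a link. In the latter case $E=E'$ and $k=0$, which was excluded.

Any other divisor is of a type listed in \eqref{A2}, up to sign, or equals $\br{k,\om}$. If it involves a site with $|a|>R$, its modulus is at least $ct^\beta$. If not, then $t\le2R$, and \eqref{low} or \eqref{D1} applies.
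\end{proof}

\subsection{Proof of Theorem \ref{red}}
We may take $q$ large. Using Hilbert--Schmidt norms on pairs of blocks, put
$$[K]_S=\sum_{k,E,E'}(|k|+t_E+t_{E'})^S\|\hat K_E^{E'}(k)\| .$$
Then $[KK']_0\le[K]_0[K']_0$ and $[KK']_S\le2^S([K]_S[K']_0+[K]_0[K']_S)$. Take $S$ large compared with $q/\ka_1$ and $\tau_1$. Lemma \ref{lBlock}, with $S+n+2d+1$ in place of $S$, gives $[\cR_0]_S\le1$.

Let $K_j=R^{(3/2)^j}$. We construct $U_j=e^{G_0}\cdots e^{G_{j-1}}$ such that $X^{\Phi_2U_j}=\cN_j+\cR_j$, where $\cN_j$ is constant, block diagonal and real Hamiltonian, and
$$[\cR_j]_0\le K_j^{-S/2},\qquad[\cR_j]_S\le2-2^{-j},\qquad[\cN_j-\cN_0]_{S/4},\ [U_j^{\pm1}-I]_{S/4}\le1 .$$
This holds for $j=0$. Assume it for $j$. Then $\Phi_2U_j$ is $(\ka_1,q)$-regular, uniformly in $j$. Each block of $\cN_j$ is skew-Hermitian or close to $JH$. So it is diagonalizable with bounded condition number, and its eigenvalues are within $Ct_E^{-S/4}$ of those of $\cN_0$.

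Let $|k|\le K_j$, with $k\ne0$ if $E=E'$. The eigenvalues of $\cN_j$ on $E,E'$ satisfy
\begin{equation}\label{div}
|\br{k,\om}+\nu-\nu'|\ge\tfrac12(|k|+t)^{-\tau_1},\qquad t=\max(t_E,t_{E'}).
\end{equation}
For $|k|\le t^{\ka_2}$ this follows from Lemma \ref{lBlock}. For $|k|>t^{\ka_2}$ it follows from Lemma \ref{lMel} with $i=1$.

Split $\cR_j=\cR'+\cR''+\cR'''$. Here $\cR'''$ collects the terms with $|k|+t_E+t_{E'}>K_j$, and $\cR'$ the remaining terms with $k=0$ and $E=E'$. By \eqref{div}, the equation $\p_\om G_j-[\cN_j,G_j]=\cR''$ has a unique solution supported on the indices of $\cR''$, and $[G_j]_{S'}\le CK_j^{\tau_1}[\cR'']_{S'}$ for all $S'$. By uniqueness $G_j$ is real Hamiltonian. We obtain $\cN_{j+1}=\cN_j+\cR'$ and
$$\cR_{j+1}=\cR'''+(e^{-G_j}\cR_je^{G_j}-\cR_j)-\int_0^1(e^{-tG_j}\cR''e^{tG_j}-\cR'')\,dt .$$
Hence
\begin{gather*}
[\cR_{j+1}]_0\le2K_j^{-S}+CK_j^{\tau_1-S},\qquad[\cR_{j+1}]_S\le(1+CK_j^{\tau_1-S/2})[\cR_j]_S,\\
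[G_j]_{S/4}+[\cR']_{S/4}\le CK_j^{\tau_1-S/4}.
\end{gather*}
For large $R$ these bounds close the induction and give convergence.

In the limit the remainder vanishes, so \eqref{div} holds without the restriction $|k|\le K_j$. A constant unitary map on each class diagonalizes the limit, and this gives $\Phi$ and $A'$. Applying \eqref{div} to $2k$ and $\nu'=-\nu$ gives \eqref{first}, except for $k=0$ on $(\C^2)^\F$. There $JH'$ has a bounded inverse, since a simple eigenvalue of the Hamiltonian matrix $JH$ is not zero. \qed

\section{Homological equation}

Put $T_1=N^{(1+\vt)/\beta}$, $T_2=N^{(1+2\vt)/\beta}$ and $T_3=N^{2/\beta}$. An operator $L=\p_\om-J(A+B)$ is {\it $N$-good} if:
\begin{itemize}
\item[(a)] $|\br{k,\om}|\ge N^{-n-2}$ for $0<|k|\le N$;
\item[(b)] there is an operator $G=\pi_{T_3}G\Pi_N\pi_{T_1}$ on $L^2(\T^n,Y_0)$ which shifts Fourier modes by at most $N^{1-\vt}$, with $\|G\|\le N^{\tau_0}$ and $\|LG-\Pi_N\pi_{T_1}\|\le N^{-1}$.
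\end{itemize}

\begin{lemma}\label{lGood}
There is $\tau_0$ such that, if $q$ is large in Theorem \ref{red}, then $L$ is $N$-good for all $\rho\in\D'$ and $N\ge R^{1+\beta}$. Moreover, (a) holds with $N^{-n-1}$ and the last bound in (b) holds with $N^{-2}$.
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{D1}. Let $L'=\p_\om-JA'$, so that $L\Phi=\Phi L'$. Denote by $\flat$ the truncation of a matrix function to the modes $|l|\le N^{1-\vt}/2$, and put
$$G=\pi_{T_3}\Phi_\flat\,\pi_{T_2}(L')^{-1}(\Phi^{-1})_\flat\,\Pi_N\pi_{T_1}.$$
By \eqref{first}, $\pi_{T_2}(L')^{-1}\Pi_{2N}$ is bounded by a power of $N$ which does not depend on $q$. Since $T_2^{\ka_1}\le N^{1-2\vt}$, \eqref{tail} shows that
$$(\pi_{T_3}\Phi_\flat-\Phi)\pi_{T_2}\qquad\text{and}\qquad(\pi_{T_2}(\Phi^{-1})_\flat-\Phi^{-1})\pi_{T_1}$$
are $O(N^{C-cq})$ in $C^1(\T^n,\mathcal B(Y_0,Y_\beta))$. This bounds $G$ and gives $LG=\Pi_N\pi_{T_1}+O(N^{C-cq})$.
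\end{proof}

We now drop \eqref{hyp}. Let $\|u\|_{q,\sigma}^2=\sum_ke^{2\sigma|k|}\|\hat u(k)\|_q^2$.

\begin{lemma}\label{lHom}
There are $0<c_1<1/2$ and $C_1\ge1$ with the following property. Let $N$ be large and $\sigma=N^{\vt-1}$. Let $B$ be real symmetric, and assume
\begin{equation}\label{Ban}
|\om-\om_{\rm up}|_{C^2}\le1,\qquad\sum_ke^{\sigma|k|/2}\|\p_\rho^j\hat B(k)\|_{Y_p\to Y_{p'}}\le1\quad(|j|\le2).
\end{equation}
If $L(\rho_0)$ is $N$-good, then for $|\rho-\rho_0|\le3N^{-C_1}$ there is a real operator $\mathcal S(\rho)$, of class $C^2$ in $\rho$, such that
$$\Pi_NL\mathcal Sg=\Pi_Ng,\qquad\|\p_\rho^j\mathcal Sg\|_{p'+\beta,c_1\sigma}\le N^C\|g\|_{p',c_1\sigma}.$$
\end{lemma}

\begin{proof}
By symmetry and interpolation, \eqref{Ban} also holds for the norm from $Y_{m_+}$ to $Y_0$. Work first at $\rho_0$, and let $0\le\sigma'\le\sigma/2$. Put $G'=-(JA)^{-1}\Pi_N(1-\pi_{T_1})$. The operator $LG'-\Pi_N(1-\pi_{T_1})$ has norm
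$$O(NT_1^{-\beta}+T_1^{m_+-\beta})=o(1),$$
both for $\|\cdot\|_{0,\sigma'}$ and for $\|\cdot\|_{p',\sigma'}$.

The operator $LG-\Pi_N\pi_{T_1}$ has norm at most $N^{C_0}$ from $\|\cdot\|_{0,\sigma'}$ to $\|\cdot\|_{p',\sigma'}$, because $G=\pi_{T_3}G$ shifts modes by at most $1/\sigma$. Its norm for $\|\cdot\|_{0,0}$ is at most $N^{-1}$. By the three lines theorem its norm for $\|\cdot\|_{0,c_1\sigma}$ is $o(1)$, if $c_1$ is small.

Therefore $\mathcal E=\Pi_NL(G+G')-\Pi_N$ has norm at most $1/4$ for
$$\|g\|_{0,c_1\sigma}+N^{-C_0-1}\|g\|_{p',c_1\sigma}.$$
Keep $G+G'$ fixed and let $\rho$ vary in $L$. The first two derivatives of $\mathcal E$ are $O(N^C)$, so $\|\mathcal E\|\le1/2$ on the stated ball if $C_1$ is large. Take for $\mathcal S$ the real part of $(G+G')(I+\mathcal E)^{-1}\Pi_N$.
\end{proof}

\section{Proof of the KAM theorem}

We fix $q$ and $s$ so that Theorem \ref{red} and Lemma \ref{lGood} apply, and we take $p_0=2s+2|m|+\beta$. Then
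\begin{equation}\label{rank}
|u\otimes v+v\otimes u|_{m,s}\le C\|u\|_{p'}\|v\|_{p'} .
\end{equation}

\subsection{The basic step}
Write the Taylor expansion of $f$ in $(r,w)$ as
$$f=f^0+\br{f^r,r}+\br{f^w,w}+\tfrac12\br{f^{rr}r,r}+\br{f^{wr}r,w}+\tfrac12\br{Bw,w}+\dots$$
The {\it jet} $f^T$ is the sum of the first three terms. Let $h=\br{\om,r}+\frac12\br{w,Aw}$ and $L=\p_\om-J(A+B)$.

\begin{lemma}\label{lStep}
Let $N$ be large, $\sigma=N^{\vt-1}$ and $d_N=N^{-C_1}$. Assume \eqref{Ban} and $|f|_{\sigma,\mu}\le1$. Let $L$ be $N$-good on a set $\mathcal G$, and let $|f^T|_{\sigma,\mu}\le\epsilon\le N^{-C_2}$ when $\rho$ is restricted to the $3d_N$-neighbourhood of $\mathcal G$, with $C_2$ large. Put $\sigma_+=c_1\sigma/10$ and $\mu_+=\mu-\sigma$.

Then for all $\rho\in\D$ there is a real holomorphic symplectic map $\Psi:\cO(\sigma_+,\mu_+)\to\cO(\sigma,\mu)$, of the form described in Theorem \ref{main}(i), such that
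$$(h+f)\circ\Psi=\mathrm{const}+h+\br{\tilde\om,r}+f_+ .$$
The quantities $\|\Psi-\mathrm{id}\|_{C^1}$, $|\tilde\om|_{C^2}$ and $|f_+-f|_{\sigma_+,\mu_+}$ are at most $N^C\epsilon$. On the $d_N$-neighbourhood of $\mathcal G$,
$$|f_+^T|_{\sigma_+,\mu_+}\le N^C\big(\epsilon^2+e^{-cN^\vt}\epsilon\big).$$
\end{lemma}

\begin{proof}
Let $\Psi^t$ be the flow of $S=S^0(\theta)+\br{S^r(\theta),r}-\br{Ju(\theta),w}$, and let $\Psi=\Psi^1$. The derivative along this flow is
$$\mathcal XF=\br{\p_\theta F,S^r}-\br{\p_rF,\p_\theta S}+\br{\nabla_wF,u},$$
so $\Psi$ has the required form. The equation
\begin{equation}\label{hom}
f^T+\mathcal Xh+\big(\mathcal X(f-f^T)\big)^T=\tilde c+\br{\tilde\om,r}
\end{equation}
is the triangular system
\begin{align*}
\p_\om S^0&=f^0-\tilde c,\\
Lu&=J(f^w-f^{wr}\p_\theta S^0),\\
\p_\om S^r&=f^r-f^{rr}\p_\theta S^0+{}^t\!f^{wr}u-\tilde\om .
\end{align*}
On a ball of radius $3d_N$ centred in $\mathcal G$ we solve its projection by $\Pi_N$, using (a) and Lemma \ref{lHom}. The mean values determine $\tilde c$ and $\tilde\om$. On the strip of width $c_1\sigma/4$, with two $\rho$-derivatives, the solution is $O(N^C\epsilon)$, where $u$ is measured in $Y_{p'+\beta}$. The error in \eqref{hom} contains only modes $|k|>N$, so it is $O(N^Ce^{-cN^\vt}\epsilon)$ there.

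Take as centres a maximal $d_N$-separated subset of $\mathcal G$. Choose cutoffs supported in the balls, with sum $1$ on the $d_N$-neighbourhood of $\mathcal G$ and with $C^2$ norms $O(N^C)$. Use them to glue $S,\tilde c,\tilde\om$. Since \eqref{hom} is linear, the error estimate persists on that neighbourhood. The bound on the solution now holds on all of $\D$.

Shrink the strip and the radius by a small multiple of $\sigma$. Then
$$|\mathcal XF|\le N^C\epsilon|F|,\qquad|F\circ\Psi^t|\le C|F|,\qquad|\mathcal Xh|\le N^C\epsilon .$$
For the functions and their gradients these are Cauchy estimates. For the Hessians, recall that $\Psi^t$ translates $w$ and changes $r$ by a function affine in $w$, with coefficients in $Y_{p'}$. So $\nabla_w^2(\mathcal XF)-\mathcal X\nabla_w^2F$ and $\nabla_w^2(F\circ\Psi^t)-(\nabla_w^2F)\circ\Psi^t$ are finite sums of terms covered by \eqref{rank}. The bound on $\mathcal Xh=-\p_\om S+\br{Au,w}$ uses $u\in Y_{p'+\beta}$. Finally,
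$$f_+=f+\mathcal X(h+f)-\tilde c-\br{\tilde\om,r}+\int_0^1(1-t)\big(\mathcal X^2(h+f)\big)\circ\Psi^t\,dt .$$
Its jet is the error in \eqref{hom}, plus the jets of $\mathcal Xf^T$ and of the integral. The last two are $O(N^C\epsilon^2)$.
\end{proof}

\subsection{The infinite induction}
Let $c_0=c_1/10$ and $\gamma=\min(3/2,c_0^{-\vt})>1$. Starting from $f_0=f$, $\om_0=\om_{\rm up}$ and $\mu_0=\mu$, put
$$\sigma_j=\eps^{\alpha_0}c_0^j,\qquad N_j=\sigma_j^{-1/(1-\vt)},\qquad\mu_{j+1}=\mu_j-\sigma_j,\qquad\eps_j=(C\eps)^{\gamma^j}.$$
Given any constant $C'$, if $\alpha_0>0$ and then $\eps$ are small, we have for all $j$
$$N_j^{C'}\le\eps_j^{-1/8},\qquad e^{-cN_j^\vt}\le\eps_j,\qquad3d_{N_{j+1}}\le d_{N_j},\qquad\mu_j\ge3\mu/4 .$$
Let $L_j$ be the operator associated with $\om_j$ and $f_j$. Let $\mathcal G_j$ be the set of $\rho$ for which $L_i$ is $N_i$-good for all $i\le j$. Applying Lemma \ref{lStep} repeatedly, with $\mathcal G=\mathcal G_j$, we get maps $\Psi_j$ and
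\begin{equation}\label{inc}
|f_{j+1}-f_j|_{\sigma_{j+1},\mu_{j+1}}+|\om_{j+1}-\om_j|_{C^2}+\|\Psi_j-\mathrm{id}\|_{C^1}\le\eps_j^{7/8}
\end{equation}
on all of $\D$. We also get $|f_{j+1}^T|\le2\eps_j^{15/8}\le\eps_{j+1}$ on the $d_{N_j}$-neighbourhood of $\mathcal G_j$. Condition \eqref{Ban} persists, because the $i$-th increment of $B$ adds at most $C\sigma_{i+1}^{-n}\eps_i^{7/8}$ to the sum.

The $\eps_j$ decrease faster than any power of $\sigma_j$. So by \eqref{inc} and Cauchy estimates, $f_j$ and $\Psi_0\circ\dots\circ\Psi_j$ converge in $C^\infty$ for real $\theta$, for every $\rho\in\D$. Let $\om'$, $B$ and $L_\infty$ be the limits of the frequencies, the Hessians and the operators. Choose $R=\eps^{-\alpha_1}$, with $\alpha_1>0$ so small that $R^{-s}\ge\sqrt\eps$ and $R^{1+\beta}\le N_0$. Then $\om'$ and $B$ satisfy \eqref{hyp}, even with $\sqrt\eps$ in place of $R^{-s}$. Theorem \ref{red} provides the set $\D'$ and proves (ii).

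Let $\rho\in\D'$. Lemma \ref{lGood} applies to $L_\infty$ with $N=N_j$. By \eqref{inc}, both $N_j|\om_j-\om'|$ and $\|(L_j-L_\infty)G\|$ are at most $N_j^C\eps_j^{7/8}\le N_j^{-n-2}$. Hence $L_j$ is $N_j$-good for every $j$. Thus $\rho\in\bigcap\mathcal G_j$, and the jet of $\lim f_j$ vanishes. This proves (i). \qed

\section{Examples}\label{sEx}

\subsection{Fractional Schr\"odinger and wave equations}
On any flat torus consider
\begin{gather}
-\ii u_t=(|D|^\beta+1+M_\rho)u+\eps\br D^b(\p_{\bar v}F)(x,v,\bar v),\qquad v=\br D^bu,\label{NLS}\\
u_{tt}+(|D|^{2\beta}+1+M_\rho)u+\eps\br D^b(\p_vF)(x,v)=0,\qquad v=\br D^bu,\quad b\ge0.\label{NLW}
\end{gather}
Here $F$ is real, smooth in $x$, and analytic for small $v$, uniformly in $x$. The operator $M_\rho$ multiplies $n$ chosen modes by $\rho_1,\dots,\rho_n>0$ and vanishes on their orthogonal complement. The modes are exponentials in \eqref{NLS} and cosines in \eqref{NLW}. Introduce action-angle variables for them around small positive actions.

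Conditions A1 and A2 hold, since $\om$ is a diffeomorphism and the $\lambda_a$ are positive and independent of $\rho$. Put $m=2b$ in \eqref{NLS} and $m=2b-\beta$ in \eqref{NLW}. Condition R1 holds because $H^{p-m/2}$ is an algebra for large $p$. Apart from finitely many rows and columns, the Hessian has entries $\phi(a)\hat g(a\mp a')\phi(a')$, where $\phi$ is a symbol of order $m/2$ and $g\in H^{p-m/2}$. So R2 holds with $\delta=1$.

For small $\eps$ and most $\rho$, Theorem \ref{main} therefore gives reducible, linearly stable quasi-periodic solutions whenever $m<m_c(\beta)$. This includes \eqref{NLS} with $b=0$ and any $0<\beta<2$. It also includes \eqref{NLW} with $1\le\beta\le2$ and any $b<1$, in particular the wave and beam equations. For the wave equation, $b=1$ would be quasi-linear.

\subsection{Perturbations of higher order: proof of Theorem \ref{sharp}}
Take the standard norm, $\F=\emptyset$, $\cL_\infty=\Z^d$, $\lambda_a=|a|^\beta+1$ and $\om(\rho)=\rho\in\D\subset[1,2]^n$. Our $f$ will be quadratic in $w$ and independent of $r$. For any $\Psi$ as in (i), the equation in (ii) is then the $w$-equation of $h+f$, up to a diffeomorphism of $\T^n$. So the conclusion of Theorem \ref{main} would imply that its propagator $U^t(\theta)$ satisfies
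\begin{equation}\label{bd}
\sup_{t,\theta}\big(\|U^t(\theta)\|_{Y_0\to Y_0}+\|\p_\theta U^t(\theta)\|_{Y_\beta\to Y_0}\big)<\infty .
\end{equation}

If $\beta\le1$, then $m>\beta$. Take $f=\eps\Re\sum\br a^mz_az_{-a}$. The exponents $\pm(\eps^2\br a^{2m}-\lambda_a^2)^{1/2}$ are real and nonzero for large $a$, so \eqref{bd} fails.

Let $\beta>1$. We shall build, at high frequencies, a state whose return map approximates a skew product of Anzai type \cite{An}. Here $R$ is a large integer and $M=\beta+2$.

{\it A model operator.} Consider functions $e^{\ii Rx_3}\psi(X)$, with the following choices.
\begin{itemize}
\item If $\beta>2$, let $\ell=1$, $X=x_1\in\T$, $\mathsf H_0=-\Delta_X$ and $W=\cos2X$. Let $e_1,e_2$ be the normalizations of $\cos X,\sin X$, and let $T_y$ be the translations.
\item If $\beta\le2$, choose $\gamma\in(1-\beta/2,1)$ with $\beta-2+4\gamma<m$. This is possible because $m>2-\beta$. Let $\ell=R^\gamma$, $X=\ell(x_1,x_2)\in\R^2$, $\mathsf H_0=-\Delta_X+|X|^2$ and $W=X_1^2-X_2^2$. Let $e_j$ be the normalization of $X_je^{-|X|^2/2}$, and let $T_y$ be the rotations.
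\end{itemize}
Put $\Omega=\frac\beta2R^{\beta-2}\ell^2$ and $\zeta=\ell^2/R^2$. Both $\Omega^{-1}$ and $\zeta$ decay like powers of $R$. On our functions $|D|^\beta-R^\beta$, with $\Omega|X|^2$ added in the second case, acts as an operator with Taylor expansion
$$\mathsf H\sim\Omega\Big(\mathsf H_0+\sum_{i\ge1}c_i\zeta^i\Delta_X^{i+1}\Big).$$
Both $\mathsf H$ and $W$ preserve the parity in each variable. In its parity class, $e_j$ belongs to a simple eigenvalue $E_0$ of $\mathsf H_0$. Also $(We_1,e_1)-(We_2,e_2)\ge1$.

{\it A pulse.} Let $b(t)=\sqrt{K/\pi}\,e^{-Kt^2}$ with $K=C_0\log R$. Fix $C_0$ so large that $b$ and each of its derivatives are $O(R^{-M-1}e^{-t^2})$ for $|t|\ge1/2$. For $0\le c\le4$ we seek solutions $\exp(\ii\int E_j)\psi_j$ of
\begin{equation}\label{pulse}
-\ii\dot z=(\mathsf H+cb(t)W)z,\qquad|t|\le1/2,
\end{equation}
with $(\psi_j,e_j)=1$. This means
$$(\mathsf H_0-E_0)\psi_j=(E_j/\Omega-E_0)\psi_j-\sum_{i\ge1}c_i\zeta^i\Delta_X^{i+1}\psi_j-\Omega^{-1}(cbW\psi_j+\ii\dot\psi_j).$$
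In the parity class of $e_j$ there is a unique solution in formal powers of $\zeta$ and $\Omega^{-1}$ with leading terms $e_j$ and $E_0$. At each order, the coefficient of $E_j/\Omega$ is chosen to make the right side orthogonal to $e_j$. The coefficients of $\psi_j$ are finite combinations of eigenfunctions of $\mathsf H_0$, and they are polynomials in $cb$ and its derivatives. These derivatives are bounded by powers of $\log R$. So a long truncation solves \eqref{pulse} up to $O(R^{-M})$ in $L^2$.

For $c=0$ we get stationary approximate solutions $\psi_1^0,\psi_2^0$. The same recursion can then be solved from $e_1+\ii e_2$ in the class of angular momentum one. By uniqueness, $\psi_1^0$ and $\psi_2^0$ have the same real energy, and $\psi_\pm=\psi_1^0\pm\ii\psi_2^0$ satisfy $T_y\psi_\pm=e^{\pm\ii y}\psi_\pm$.

For any $c$ we have $\psi_j(\pm1/2)=\psi_j^0+O(R^{-M})$. Conservation of the $L^2$ norm shows that $\phi_j=\int_{-1/2}^{1/2}E_j$ is real up to $O(R^{-M})$. Moreover
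$$\phi_1-\phi_2=c\big((We_1,e_1)-(We_2,e_2)\big)+o(1).$$
So we can choose $c$ with $\Re(\phi_1-\phi_2)=\pi$. Up to $O(R^{-M})$, the pulse then sends $\psi_\pm$ to $e^{\ii\phi_1}\psi_\mp$. With $W_y=T_yWT_{-y}$ in place of $W$, it sends $\psi_+$ to $e^{\ii\phi_1-2\ii y}\psi_-$.

{\it The perturbation.} Put $t_j=(\theta_1-2\pi j)/\om_1$, $y_j=\theta_2-\om_2t_j$ and
$$V_R=c\sum_{j\in\Z}\big(b(t_j-1)W_{y_j}+b(t_j-2)W\big).$$
If $\beta\le2$, add $\Omega|X|^2$, and multiply the sum by a fixed cutoff in $(x_1,x_2)$ which equals $1$ near $0$. The function $V_R$ is entire and periodic in $\theta$. On $|\Im\theta|<\sigma$ the Gaussians grow by a factor at most $R^{C_0\sigma^2}$. So for small $\sigma$ there is $m'<m$ such that $V_R$, with two $\rho$-derivatives and any number of $x$-derivatives, is $O(R^{m'})$.

Let $\chi_R$ be a smooth cutoff at scale $R$, equal to $1$ within $R/4$ of $(0,0,R,0,\dots)$ and supported within $R/2$ of it. With $u=\sum z_ae^{\ii\br{a,x}}$, set
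$$f=\sum_{R=10^i,\ i\ge i_0}\ (2\pi)^{-d}\int_{\T^d}V_R\,|\chi_R(D)u|^2\,dx .$$
Each term has norm $O(R^{m'-m})$, for any $s$ and $p$. So $f$ is arbitrarily small for large $i_0$. Its propagator is unitary on $Y_0$.

If $\beta\le2$, periodize the approximate solutions in $(x_1,x_2)$. Periodization commutes with $|D|^\beta$. The solutions are concentrated at distance $\ell^{-1}$ in space and $\ell$ in frequency, so the cutoffs and the other terms of $f$ cause errors $O(R^{-\infty})$. Let $\psi$ be the normalized state obtained from $\psi_+$.

Along the orbit starting at $\theta=(0,y,0,\dots)$ we have $t_0=t$ and $y_0=y$. During one period $T=2\pi/\om_1$ the state meets the pulse $W_y$ and then the pulse $W$. So it is multiplied by $e^{-2\ii y}$ and by a phase independent of $y$, up to $O(R^{-M})$. Meanwhile $y$ becomes $y+\om_2T$. Therefore
$$U^{jT}(0,y,0,\dots)\psi=e^{\ii\varphi_j-2\ii jy}\psi+O(jR^{-M}),$$
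with $\varphi_j$ real and independent of $y$. Take $j=\lfloor R^{\beta+1}\rfloor$. The values at $y=0$ and $y=\pi/(2j)$ are at distance $2+o(1)$ in $Y_0$. But \eqref{bd} would bound this distance by $CR^\beta/j$, which tends to $0$. So \eqref{bd} fails for every $\rho$. \qed

\appendix
\section{Transversality}

\begin{lemma}\label{lPack}
Let $M(t)$ be a $C^2$ family of complex $D\times D$ matrices on an interval of bounded length, with $\|M''\|\le K$ and $K\ge1$. Let $\Sigma$ be the set of $t$ for which there are unit vectors $x,y$ with
$$\|M(t)x\|\le\epsilon,\qquad\|M(t)^*y\|\le\epsilon,\qquad|(M'(t)x,y)|\ge1 .$$
Then $\Leb\Sigma\le CKD^3\epsilon$.
\end{lemma}

\begin{proof}
Let $I$ be an interval of length $1/(8KD)$, and let $t_*\in I$. Suppose $\Sigma\cap I$ contains points $t_0,\dots,t_D$ at mutual distances at least $8D\epsilon$, with vectors $x_i,y_i$. For $i\ne j$ we have $|((M(t_i)-M(t_j))x_i,y_j)|\le2\epsilon$. Hence
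$$|(M'(t_*)x_i,y_j)|\le\frac3{8D}\quad(i\ne j),\qquad|(M'(t_*)x_i,y_i)|\ge\frac78 .$$
This matrix of size $D+1$ is strictly diagonally dominant, yet its rank is at most $D$. This is impossible. So $\Sigma\cap I$ is covered by $D$ intervals of length $16D\epsilon$. It remains to sum over $O(KD)$ intervals $I$.
\end{proof}

\end{document}
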